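\documentclass[a4paper,oneside,11pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent\emph{Proof.}}{\ $\Box$\medskip}
\title{Dynamics near infinity and measure of maximal entropy for polynomial mappings in $\C^k$ with a dominant first degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a dominant polynomial mapping of $\C^k$ whose dynamical degrees satisfy $\lambda_1>\lambda_2$. With no other assumption, we prove that $f$ has an ergodic hyperbolic measure of maximal entropy $\log\lambda_1$. We also construct a compactification of $\C^k$ on which an iterate of $f$ is algebraically stable and contracts all the divisors at infinity to a superattracting point. Outside the basin of this point, the escape rate is at most $\lambda_2$.
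\end{abstract}

\noindent\textbf{MSC:} 37F80, 32H50, 37A35\\
\noindent\textbf{Keywords:} Polynomial mapping, measure of maximal entropy, algebraic stability, escape rate.

\section{Introduction}

This paper is about the dominant polynomial mappings $f$ of $\C^k$, $k\geq2$, whose first dynamical degree $\lambda_1$ is strictly larger than the second one $\lambda_2$. H\'enon maps are the simplest examples. In $\C^3$, if an automorphism and its inverse have different first dynamical degrees, one of the two is of this type. A conjecture of Guedj \cite{Gu1,Gu2} predicts a hyperbolic measure of maximal entropy for all these maps. The obstacle lies at infinity. The map need not be proper, nor algebraically stable on $\PP^k$, and an orbit may follow the indeterminacy set for a long time, escape slowly, or come back.\\

In dimension two, slowly escaping orbits were described in \cite{DDS} and \cite{Vi} by means of itineraries between indeterminacy points. For the maps of \cite{Vi}, which satisfy $\lambda_2>\lambda_1$, the escape rates can fill an interval ending at $\lambda_1$. Favre and Jonsson \cite{FJ} proved that the picture is quite different when $\lambda_2<\lambda_1$: a compactification of $\C^2$ carries a superattracting point at infinity, the Green function is continuous, and no escape rate lies between $\lambda_2$ and $\lambda_1$. Starting from there, Diller, Dujardin and Guedj \cite{DDG} obtained a measure of maximal entropy. The proofs in \cite{FJ}, like their extension to affine surfaces \cite{Ab}, rest on the fact that the valuations at infinity form a tree.\\

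In higher dimension, invariant currents and measures have been constructed under hypotheses on the indeterminacy sets, see \cite{Si,GS,DS1,DTV,GV}. Without such hypotheses, Dang and Favre \cite{DF} proved that $\deg f^n\sim c\lambda_1^n$ when $\lambda_1^2>\lambda_2$. They also produced an eigenvaluation and deduced that $\lambda_1$ is algebraic; their properness assumption was removed in \cite{AX}. These results do not describe the orbits of $f$.\\

Here the only hypothesis is $\lambda_1>\lambda_2$. Our main result, Theorem \ref{main}, gives an ergodic measure of entropy $\log\lambda_1=h_{\rm top}(f)$, with one positive and $k-1$ negative Lyapunov exponents. This settles the existence and hyperbolicity parts of Guedj's conjecture for these maps, and hence for every automorphism of $\C^3$ to which the conjecture applies. Uniqueness and mixing, which are also conjectured, are not proved here.

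We also extend the Favre--Jonsson picture to every dimension. Theorem \ref{compact} provides a normal projective compactification on which all large iterates are algebraically stable and send the divisors at infinity to one superattracting point. Theorem \ref{green} gives a continuous Green function $G$ such that
$$\log^+\|f^n(x)\|=\lambda_1^nG(x)+O\big((\lambda_2+\varepsilon)^n(1+\log^+\|x\|)\big)$$
uniformly on $\C^k$.\\

Our main tool is an elementary count. On the preimage of a hypersurface by $f^n$, the components of $f^n$ have poles of order at most about $\lambda_2^n$, against $\lambda_1^n$ on a generic line. Together with the maximum principle in one variable, this replaces the valuative tree.

We first use the count to study the degrees of the iterates. Next we construct the Green function and the compactification. Then we push forward equilibrium measures of a line, as in \cite{BS,DTV}. The main point is that these measures have bounded logarithmic moments, so that no mass is lost at infinity. We end with examples showing the role of the hypothesis.

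\section{Polynomial maps with a dominant first degree}

\subsection{Dynamical degrees}\label{tools}

Let $f$ be a dominant polynomial map of $\C^k$. For a rational function $Q$ we write $Q_n=Q\circ f^n$. If $Q$ is a nonzero polynomial, $Q^+$ is its homogeneous part of highest degree, and $Q_n^+$ means $(Q_n)^+$. We set $h(x)=\log^+\|x\|$ and normalize $dd^c$ so that $dd^c\log|t|$ is a Dirac mass in $\C$.

On a resolution of the graph of $f^n$ in $\PP^k\times\PP^k$, let $H$ and $H'$ be the pull-backs of the hyperplane classes of the source and of the target. Put
$$d_n=H^{k-1}\cdot H'=\deg f^n,\qquad e_n=H^{k-2}\cdot H'^2 .$$
Then $\lambda_1=\lim d_n^{1/n}$ and $\lambda_2=\lim e_n^{1/n}\geq1$, and the other dynamical degrees $\lambda_p$ are defined in the same way. By submultiplicativity, $d_n\geq\lambda_1^n$. The sequence $(\lambda_p)$ is log-concave, so $\lambda_1>\lambda_2$ means that $\lambda_1$ is strictly larger than all the other degrees. In that case we have the following two facts on the extension of $f$ to $\PP^k$.

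\begin{theorem}[\cite{DS2,Gu1}]\label{upper}
We have $h_{\rm top}(f)\leq\log\lambda_1$. An invariant probability measure which does not charge the orbit of the indeterminacy set has entropy at most $h_{\rm top}(f)$.
\end{theorem}

\begin{theorem}[\cite{DT}]\label{dethelin}
Let $\mu$ be an ergodic invariant probability measure of entropy $\log\lambda_1$. Assume that the logarithm of the distance to the union of the critical and indeterminacy sets is $\mu$-integrable. Then the Lyapunov exponents of $\mu$ satisfy
\begin{equation}\label{exponents}
\chi_1\geq\tfrac12\log\lambda_1>0>\tfrac12\log(\lambda_2/\lambda_1)\geq\chi_2\geq\dots\geq\chi_k .
\end{equation}
\end{theorem}

We will also use Siu's inequality \cite[Theorem 2.2.15]{La}: if $A$ and $B$ are nef $\mathbb{Q}$-divisors on a projective variety of dimension $k$ and $A^k>kA^{k-1}\cdot B$, then $A-B$ is big. Here is the count announced in the introduction.

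\begin{lemma}\label{count}
Let $A,B$ be nonconstant polynomials and $\varphi:\C^2\to\C^k$ a polynomial map of degree $r\geq 1$. Then $A_n\circ\varphi$ and $B_n\circ\varphi$ have at most $r^2\deg A\,\deg B\;e_n$ isolated common zeros.
\end{lemma}
\begin{proof}
An isolated zero of a holomorphic map from $\C^2$ to $\C^2$ persists under perturbation. So we may take $A$, $B$ and $\varphi$ generic of the given degrees. By Bertini's theorem on the resolved graph, $V=\{A_n=B_n=0\}$ has codimension $2$ and degree at most $\deg A\,\deg B\;e_n$. The map $\varphi$ extends to a morphism $\PP^2\to\PP^k$, and $\varphi_*[\PP^2]$ has degree $r^2$. B\'ezout's theorem gives the bound.
\end{proof}

\subsection{Choice of a direction}\label{direction}

From now on, except in Section \ref{examples}, we assume $\lambda_1>\lambda_2$. We write $\lambda=\lambda_1$ and fix $\rho$ with $\lambda_2<\rho<\lambda$. Thus $\rho>1$ and $e_n\lesssim\rho^n$.

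Avoiding countably many proper subspaces, choose a basis $P^{(1)},\dots,P^{(k)}$ of linear forms such that $\deg P^{(i)}_n=d_n$ for all $i$ and $n$. Put $P=P^{(1)}$. Avoiding countably many hypersurfaces, choose $a\in\C^k$ at which none of the $(P^{(i)}_n)^+$ vanishes. After a linear change of coordinates, $x=(t,y)\in\C\times\C^{k-1}$ and $a=(1,0)$.

We call a nonzero polynomial $Q$ \emph{regular} if $Q^+(a)\neq0$. On each line $y=\mathrm{const}$, it then has degree $\deg Q$ and leading coefficient $Q^+(a)$.

\begin{lemma}\label{regular}
If $Q$ is a nonzero polynomial and $e_n\deg Q<d_n$, then $Q_n$ is regular. In particular this holds for all large $n$.
\end{lemma}
\begin{proof}
Suppose that $Q_n^+(a)=0$, and pick $b$ with $Q_n^+(b)\neq0$. In the plane spanned by $a$ and $b$, the curve $Q_n=0$ has a branch at infinity in the direction $a$. Along this branch $|P_n|$ is comparable to $\|x\|^{d_n}$, so $P_n$ has a pole of order at least $d_n$. Hence $P_n$ takes a generic value at $d_n$ or more isolated points of the curve. This contradicts Lemma \ref{count}.
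\end{proof}

\subsection{Degrees of the iterates, eigenvaluation}

The limit in the next proposition is, up to sign, the eigenvaluation of \cite{DF,AX}. We need an error term which tends to zero, so we give a direct proof.

\begin{proposition}\label{degrees}
There is $c_0\geq1$ such that $d_n=c_0\lambda^n+O((\rho/\lambda)^n)$. For every nonzero polynomial $Q$, the limit $v(Q)=\lim \deg Q_n/d_n$ exists, and
\begin{equation}\label{deg}
|\deg Q_n-v(Q)d_n|\leq C\deg Q\;(\rho/\lambda)^n
\end{equation}
with $C$ independent of $Q$ and $n$. If $Q$ is nonconstant, then $v(Q)>0$.
\end{proposition}
\begin{proof}
Let $Q$ be nonconstant, $q_n=\deg Q_n$ and $d=d_1$. Let $J$ be the Jacobian determinant of $f$. Fix $n$, and take $b\in\C^k$ at which $J^+,P_n^+,P_{n+1}^+,Q_n^+,Q_{n+1}^+$ are all nonzero. Consider
$$\varphi(t,s)=f(tb)+sb .$$
Give $t$ the weight $1$ and $s$ the weight $\sigma\in\mathbb{R}$. Let $\alpha(\sigma)$ and $\beta(\sigma)$ be the weighted degrees of $P_n\circ\varphi$ and $Q_n\circ\varphi$. These are continuous, nondecreasing, piecewise affine functions of $\sigma$. They are also the growth exponents of the two polynomials along $s=ct^\sigma$, $t\to+\infty$, for generic $c$.

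For $\sigma=d+1$ we have $\varphi=s(b+o(1))$, so $(\alpha,\beta)=(\sigma d_n,\sigma q_n)$. Next, $\|Df(tb)^{-1}\|\lesssim t^{(k-1)d}$, and the second derivatives of $f$ are $O(t^d)$ on the unit ball centered at $tb$. By the inverse function theorem, the image of this ball contains a ball of radius $\gtrsim t^{-2kd}$ centered at $f(tb)$. So for $\sigma=-3kd$ we have $\varphi=f(tb+O(1))$, and $(\alpha,\beta)=(d_{n+1},q_{n+1})$.

Now let $\sigma$ be irrational. The leading terms of $P_n\circ\varphi$ and $Q_n\circ\varphi$ are multiples of single monomials $t^is^j$ and $t^{i'}s^{j'}$, and $\alpha\beta'-\beta\alpha'=ij'-i'j$. Suppose that this integer is not zero. Then the two polynomials are algebraically independent. For the weighted degree, the field they generate has value group $\mathbb{Z}\alpha+\mathbb{Z}\beta$, which has index $|ij'-i'j|$ in the value group $\mathbb{Z}+\mathbb{Z}\sigma$ of $\C(t,s)$. This index is at most the degree of the field extension, which is at most $d^2e_n\deg Q$ by Lemma \ref{count}.

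Since $\alpha\geq d_{n+1}$ on $[-3kd,d+1]$, integrating $(\beta/\alpha)'$ over this interval gives
$$\Big|\frac{q_{n+1}}{d_{n+1}}-\frac{q_n}{d_n}\Big|\lesssim\frac{e_n\deg Q}{d_{n+1}^2}\lesssim\deg Q\,\Big(\frac{\rho}{\lambda^2}\Big)^n,$$
with constants independent of $Q$ and $n$. For $Q=P_1$ we get $d_{n+1}/d_n=\lambda+O((\rho/\lambda^2)^n)$, which gives the first assertion. For general $Q$, summation gives (\ref{deg}). Finally $q_n\geq1$ for all $n$, so (\ref{deg}) forces $v(Q)>0$.
\end{proof}

Set $v(0)=-\infty$ and $v(A/B)=v(A)-v(B)$. Then $-v$ is a valuation on $\C(x)$, trivial on $\C$, and $v(g\circ f)=\lambda v(g)$. Its residue field is $\C$, in the following precise sense.

\begin{lemma}\label{residue}
Let $A,B$ be nonzero polynomials with $v(A)=v(B)$. There is $c\in\C^*$ such that $v(A-cB)<v(B)$. Consequently $A_n^+=cB_n^+$ for all large $n$.
\end{lemma}
\begin{proof}
Let $D=\max(\deg A,\deg B)$. Take $N$ such that $De_N<d_N$ and $CD(\rho/\lambda)^N<1/2$, where $C$ is the constant in (\ref{deg}). Then $A_N$ and $B_N$ are regular and have the same degree. Put $c=A_N^+(a)/B_N^+(a)$ and $Q=A-cB$. If $Q\neq0$, then $Q_N$ is regular by Lemma \ref{regular}. By the choice of $c$, this is possible only if $\deg Q_N\leq\deg B_N-1$. Now (\ref{deg}) gives $v(Q)<v(B)$.
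\end{proof}

\section{Structure of the dynamics near infinity}

We first show that all the polynomials $Q_n$ have the same size once they are normalized by their degrees. The Green function and the compactification are both deduced from this.

\subsection{Comparison of two polynomials}

Put $u_n=d_n^{-1}\log^+|P_n|$. Our aim here is the following estimate.

\begin{proposition}\label{comparison}
The sequence $(u_n)$ converges locally uniformly to a function $u\not\equiv0$ with $0\leq u\lesssim1+h$. For every nonconstant polynomial $Q$ there is $C$ such that, for all large $n$ and all $x=(t,y)$,
$$\Big|\frac{\log^+|Q_n(x)|}{\deg Q_n}-u(x)\Big|\leq C\Big(\frac\rho\lambda\Big)^n(1+\log^+\|y\|).$$
\end{proposition}

Let $Z$ be the cylinder $\{\|y\|\leq1\}$. If $A,B$ are nonconstant and all the $A_n,B_n$ are regular, define
$$M_n(A,B)=\max\{\log^+|B_n(x)|:\ x\in Z,\ |A_n(x)|\leq1\}.$$
The maximum is taken over a nonempty compact set, because $A_n$ is regular.

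\begin{lemma}\label{maxprinciple}
With $E_n=\deg A\,\deg B\;e_n$, we have on $\C^k$
$$\log^+|B_n|\leq\frac{\deg B_n}{\deg A_n}\log^+|A_n|+M_n(A,B)+E_n\log^+\|y\| .$$
\end{lemma}
\begin{proof}
Fix $w\in\C$ with $|w|\leq1$ and a unit vector $y_0$. Let $\Gamma$ be the compact Riemann surface associated with a component of the plane curve $A_n(t,sy_0)=w$. Since $A_n$ is regular, every point at infinity of this curve is a pole of $s$. By Lemma \ref{count}, the function $B_n$ on $\Gamma$ is constant or has degree at most $E_n$. Hence $B_n/s^{E_n}$ has no pole in $\{1\leq|s|\leq\infty\}$. By the maximum principle, it is bounded there by $\exp M_n(A,B)$. This proves the lemma on $\{|A_n|\leq1\}$.

On a line $y=\mathrm{const}$, the function $\log|B_n|-(\deg B_n/\deg A_n)\log|A_n|$ is subharmonic on $\{|A_n|>1\}$ and bounded near infinity. So it is at most its maximum on $\{|A_n|=1\}$, which we have just estimated.
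\end{proof}

\noindent\emph{Proof of Proposition \ref{comparison}.}
Since $P$ is a regular linear form, $h\circ f\lesssim1+u_0$ on $Z$. Apply Lemma \ref{maxprinciple} at $f(x)$, where $x\in Z$ and $|A_{n+1}(x)|\leq1$. We get
\begin{equation}\label{recursion}
M_{n+1}(A,B)\leq M_n(A,B)+C\rho^n\Big(1+\max_{Z\cap\{|A_{n+1}|\leq1\}}u_0\Big),
\end{equation}
where $C$ does not depend on $n$. We use this for three pairs, writing $M_n$ for $M_n(A,B)$.

First take $(A,B)=(P_1,P)$, and put $S_n=1+\sum_{j\leq n}M_j/d_j$. By Lemma \ref{maxprinciple}, $u_j\leq u_{j+1}+M_j/d_j$ on $Z$. So $1+u_0\leq S_{n+1}$ at the points of $Z$ where $u_{n+2}=0$, and (\ref{recursion}) becomes $M_{n+1}\leq M_n+C\rho^nS_{n+1}$. As $(S_n)$ is nondecreasing and $\rho>1$, we obtain $M_n\leq C'\rho^nS_n$. Therefore
$$S_n\leq S_{n-1}+C'(\rho/\lambda)^nS_n .$$
The series $\sum(\rho/\lambda)^n$ converges, so $(S_n)$ is bounded. It follows that
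\begin{equation}\label{lower}
u_0\leq u_n+O(1)\quad\text{on }Z,\text{ uniformly in }n.
\end{equation}

Now let $Q$ be nonconstant with all the $Q_n$ regular. For $(A,B)=(P,Q)$, the maximum in (\ref{recursion}) is bounded by (\ref{lower}), so $M_n\lesssim\rho^n$. For $(A,B)=(Q,P)$, it is at most $M_{n+1}/d_{n+1}+O(1)$, again by (\ref{lower}). So
$$\big(1-C(\rho/\lambda)^n\big)M_{n+1}\leq M_n+O(\rho^n),$$
and once more $M_n\lesssim\rho^n$. Since $\deg Q_n\gtrsim\lambda^n$, Lemma \ref{maxprinciple} for these two pairs gives
$$\Big|\frac{\log^+|Q_n|}{\deg Q_n}-u_n\Big|\lesssim\Big(\frac\rho\lambda\Big)^n(1+\log^+\|y\|).$$
The case $Q=P_1$ shows that $u_n$ converges at this speed to a function $u\lesssim1+h$. By (\ref{lower}), $u\not\equiv0$. The estimate for $Q$ follows. For an arbitrary nonconstant $Q$, apply it to $Q_N$ with $N$ large, using Lemma \ref{regular}. $\Box$

\subsection{Green function and escape rate}

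As in \cite{DDS,Vi}, the \emph{upper escape rate} of a point $x$ is $\limsup(1+h(f^n(x)))^{1/n}$. It is called the \emph{escape rate} when the limit exists.

\begin{theorem}\label{green}
Let $f$ be a dominant polynomial map of $\C^k$ with $\lambda_1>\lambda_2$.
\begin{enumerate}
\item The sequence $\lambda_1^{-n}\log^+\|f^n\|$ converges locally uniformly to a continuous plurisubharmonic function $G\not\equiv0$ with $G\circ f=\lambda_1G$. The support of $dd^cG$ in $\C^k$ is the boundary of $K=\{G=0\}$.
\item For every $\rho\in(\lambda_2,\lambda_1)$ and every nonzero polynomial $Q$, we have, uniformly in $n\geq0$ and on $\C^k$,
\begin{align}
h\circ f^n&=\lambda_1^nG+O\big(\rho^n(1+h)\big),\label{est1}\\
\log^+|Q_n|&=v(Q)\lambda_1^nG+O\big(\rho^n(1+h)\big).\label{est2}
\end{align}
\item Outside $K$, the escape rate is $\lambda_1$. On $K$, the upper escape rate is at most $\lambda_2$.
\end{enumerate}
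\end{theorem}
\begin{proof}
Put $G=c_0u$. Propositions \ref{degrees} and \ref{comparison} give (\ref{est2}) for large $n$, and the estimate is trivial for each fixed $n$ and for constant $Q$. Applying it to the basis $P^{(1)},\dots,P^{(k)}$, on which $v=1$, gives (\ref{est1}). The convergence, the invariance and the third assertion follow.

On a compact subset of $\{G>0\}$, we have $|P_n|>1$ for large $n$. Hence $G$ is pluriharmonic on $\{G>0\}$. By the minimum principle, it is not pluriharmonic near any point of $\partial K$.
\end{proof}

We note a consequence of (\ref{est1}) for later use:
\begin{equation}\label{rough}
h\circ f^n\leq C\lambda^n(1+h)\quad\text{for all }n\geq0 .
\end{equation}

\subsection{Construction of the compactification}

A dominant rational self-map of a normal projective variety is called \emph{algebraically stable} if no hypersurface is sent into its indeterminacy set by an iterate. We call a fixed point $p$ of a map $g$ \emph{superattracting} if $g$ is holomorphic near $p$ and $\mathrm{dist}(g(x),p)=O(\mathrm{dist}(x,p)^2)$ in a local embedding.

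\begin{theorem}\label{compact}
Let $f$ be a dominant polynomial map of $\C^k$ with $\lambda_1>\lambda_2$. There are a normal projective variety $X$, containing $\C^k$ as a Zariski open set, and a point $p\in X\setminus\C^k$ with the following properties.
\begin{enumerate}
\item For all large $m$, the point $p$ is a superattracting fixed point of $f^m$.
\item For all large $m$, the map $f^m$ contracts every irreducible component of $X\setminus\C^k$ to $p$. In particular, it is algebraically stable on $X$.
\item A point $x\in\C^k$ satisfies $f^n(x)\to p$ if and only if $G(x)>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $C_1\geq1$ be a constant for (\ref{est1}). Choose integers $N$ and $M$ with
$$2C_1\rho^N\leq M<\lambda^N .$$
Embed $\C^k$ in a projective space, using as homogeneous coordinates all the monomials of degree at most $M$ together with the components $F_1,\dots,F_k$ of $f^N$. Let $X$ be the normalization of the closure of the image. The boundary $X\setminus\C^k$ is the zero set of the coordinate given by the monomial $1$, so it has pure codimension one. Let $\Omega$ be the Zariski open subset of the boundary where the coordinates $F_i$ do not all vanish.

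We claim that every component $E$ of the boundary meets $\Omega$. Suppose not. Then the projection which forgets the $F_i$ is defined near $E$ and is finite on $E$. It maps $X$ birationally to the Veronese image of $\PP^k$, so it sends $E$ onto the hyperplane at infinity. Hence $\mathrm{ord}_E=-\deg$. But some $F_i$ has degree $d_N>M$, and this coordinate does not vanish identically on $E$. This contradiction proves the claim.

Let $p$ be the center on $X$ of the valuation $-v$. It is a closed point by Lemma \ref{residue}. On the monomials above $v\leq M$, while $\max_iv(F_i)=\lambda^N>M$. So $p\in\Omega$.

Near a point of $\Omega$ we have $h\circ f^N\geq Mh-O(1)$. By (\ref{est1}), $\lambda^NG\geq C_1\rho^Nh-O(1)$ there. As $h$ tends to infinity at the boundary, each point of $\Omega$ has a neighborhood whose intersection with $\C^k$ lies in
$$W_c=\{G\geq c(1+h)\},\qquad\text{for }c=C_1\rho^N/(2\lambda^N).$$

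Embed an affine neighborhood $X'$ of $p$ as a closed subvariety of $\C^s$ by nonzero functions $g_1,\dots,g_s$ vanishing at $p$. Then $v(g_i)<0$. By (\ref{est2}), a nonzero polynomial $Q$ satisfies $\log|Q_m|=(v(Q)+o(1))\lambda^mG$ uniformly on $W_c$. Apply this to the numerators and denominators of the $g_i$. We find $c'>0$ such that, for all large $m$,
\begin{equation}\label{small}
\max_i|g_i\circ f^m|\leq\exp\big(-c'\lambda^m(1+h)\big)\quad\text{on }W_c .
\end{equation}
On a normal variety, a rational function which is bounded near a point is regular at that point. So the $g_i\circ f^m$ are regular and vanish on $\Omega$. This means that $f^m$ is holomorphic near $\Omega$ and $f^m(\Omega)=\{p\}$. Since $f^m$ is holomorphic on the invariant set $\C^k\cup\{p\}$, the second assertion follows.

For some $i$, the function $1/F_i$ is regular and vanishes at $p$. Thus $\|x\|^{-d_N}\lesssim|1/F_i(x)|\lesssim\mathrm{dist}(x,p)$ near $p$. By (\ref{small}), the first assertion holds as soon as $c'\lambda^m\geq2d_N$.

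Finally, (\ref{small}) is valid for every $c>0$, with $c'$ and the threshold on $m$ depending on $c$. If $G(x)>0$, a neighborhood of $x$ lies in some $W_c$, so $f^n(x)\to p$. Conversely, $G>0$ at the points of $\C^k$ close to $p$.
\end{proof}

\noindent\emph{Remark.} The proof of the first and third assertions applies to any resolution of $X$ which is an isomorphism over $\C^k$, with $p$ replaced by the center of $-v$. We do not know whether algebraic stability can also be achieved on a smooth model.

\section{The measure of maximal entropy}

We identify the line $y=0$ with $\C$ and consider on it the compactly supported probability measures
$$\nu_n^{(i)}=\frac1{d_n}dd^c\log^+|P_n^{(i)}(t,0)|,\qquad\nu_n=\nu^{(1)}_n .$$
The measure $\nu^{(i)}_n$ is carried by $\{|P^{(i)}_n|=1\}$. Our invariant measure will be a limit of the averages
$$\mu_n=\frac1n\sum_{j=0}^{n-1}(f^j)_*\nu_n .$$
We first control the leading coefficients of the $Q_n$ on the line. This allows us to bound the moments of the $\mu_n$. We then estimate the entropy.

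\subsection{Leading coefficients}

\begin{lemma}\label{lead}
There is $\gamma\in\mathbb{R}$ such that, for every nonconstant polynomial $Q$,
$$\log|Q_n^+(a)|=\gamma\deg Q_n+O(1)\qquad\text{as }n\to\infty .$$
\end{lemma}
\begin{proof}
As in \cite{DF}, the number $\lambda$ is algebraic. Indeed, $P_0,\dots,P_k$ satisfy a polynomial relation, two distinct monomials in this relation have the same value under $v$, and $v(P_j)=\lambda^j$. Let $\sum a_jT^j\in\mathbb{Z}[T]$ be the minimal polynomial of $\lambda$.

The rational function $\prod Q_j^{a_j}$ has $v=0$. By Lemma \ref{residue}, $\prod_j(Q^+_{n+j})^{a_j}$ is equal to one and the same constant $c\neq0$ for all large $n$. So $q_n=\deg Q_n$ and $s_n=\log|Q_n^+(a)|$ satisfy
$$\sum a_jq_{n+j}=0,\qquad\sum a_js_{n+j}=\log|c|$$
for large $n$. The first relation gives $q_n=\mathrm{Tr}_{\mathbb{Q}(\lambda)/\mathbb{Q}}(\theta\lambda^n)$ for some $\theta\neq0$. Every conjugate of $\lambda$ occurs in this sum with a nonzero coefficient. Since $q_n-c_0v(Q)\lambda^n\to0$, the conjugates other than $\lambda$ have modulus less than $1$.

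The second relation now shows that $s_n$ is a multiple of $\lambda^n$ up to a bounded error. Thus $s_n=\gamma_Qq_n+O(1)$ for some $\gamma_Q$. By Proposition \ref{comparison}, $q_n^{-1}\log^+|Q_n|-u_n$ tends to $0$ uniformly on the line $y=0$. Letting $t$ and then $n$ tend to infinity gives $\gamma_Q=\gamma_P$.
\end{proof}

\subsection{Construction of the measure}

The next lemma comes from Siu's inequality, in the spirit of the height inequalities of \cite{MW,Xi}.

\begin{lemma}\label{siu}
Fix $m\geq1$ and $1\leq i\leq k$, and put $\varepsilon_m=ke_m/d_m$. There are a nonzero polynomial $S$, an integer $M\geq1$ and a constant $C$ such that
$$h\circ f^m\leq\varepsilon_mh-\frac1M\log|S|+C\qquad\text{on }\{|P^{(i)}_m|\leq1\}.$$
\end{lemma}
\begin{proof}
Take a smooth projective compactification of $\C^k$ on which the identity and $f^m$ extend to morphisms to $\PP^k$, and $P_m^{(i)}$ extends to a morphism to $\PP^1$. Let $H$, $B$ and $F$ be the pull-backs of the divisors at infinity by these three morphisms. They are nef, $F^2=0$, and $B-F$ is effective. So $H^{k-2}\cdot F\cdot B\leq e_m$, while $H^{k-1}\cdot F=d_m$. For $A=\varepsilon_mH+NF$ and integers $N\to\infty$, we get
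$$A^k-kA^{k-1}\cdot B\geq kN\varepsilon_m^{k-2}\big(\varepsilon_md_m-(k-1)e_m\big)-O(1)\to+\infty .$$
Hence $A-B$ is big for some $N$. So there are $M\geq1$ and a nonzero rational function $S$ with $\mathrm{div}\,S+M(A-B)\geq0$. This means that on $\C^k$
$$\log|S|\leq M\big(\varepsilon_mh+N\log^+|P_m^{(i)}|-h\circ f^m\big)+O(1).$$
In particular $S$ is locally bounded on $\C^k$, so it is a polynomial.
\end{proof}

\begin{proposition}\label{moments}
\begin{enumerate}
\item For each nonzero polynomial $Q$, there are $N$ and $C$ such that $\int\log|Q_j|\,d\nu_n^{(i)}\geq-C$ for all $i$ and all $N\leq j\leq n$.
\item The integrals $\int h\circ f^j\,d\nu_n^{(i)}$, $0\leq j\leq n$, are uniformly bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $A,B\in\C[t]$ have degrees $\alpha,\beta\geq1$ and leading coefficients $A_*,B_*$. Let $w$ be either $\log|A|$ or $\log^+|A|$. Then $w-\log|A_*|$ is the logarithmic potential of $dd^cw$, a measure of mass $\alpha$, and the same holds for $B$. By Fubini's theorem,
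$$\int w\,dd^c\log^+|B|-\int\log^+|B|\,dd^cw=\beta\log|A_*|-\alpha\log|B_*| .$$
Take $A=Q_j(t,0)$ and $B=P_n^{(i)}(t,0)$, where $Q$ is nonconstant, $Q_j$ is regular and $j\leq n$. By Lemma \ref{lead} the terms in $\gamma$ cancel, and the right-hand side is $O(d_n)$. So
\begin{equation}\label{reciprocity}
\int w\,d\nu_n^{(i)}=\frac1{d_n}\int\log^+|P^{(i)}_n|\,dd^cw+O(1),
\end{equation}
uniformly in $j$ and $n$. The integral on the right is nonnegative, so the choice $w=\log|A|$ proves the first assertion.

Put $b_n=\max_i\int h\circ f^n\,d\nu_n^{(i)}$. Use (\ref{reciprocity}) with $Q=P^{(l)}$ and $w=\log^+|A|$, so that $dd^cw=d_j\nu_j^{(l)}$. By (\ref{rough}), $\log^+|P_n^{(i)}|\lesssim\lambda^{n-j}(1+h\circ f^j)$. Moreover $d_j/d_n\lesssim\lambda^{j-n}$. Summing over $l$, we obtain
\begin{equation}\label{transfer}
\int h\circ f^j\,d\nu_n^{(i)}\leq C_2(1+b_j)\qquad(0\leq j\leq n),
\end{equation}
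where $C_2$ depends neither on $j$ nor on $n$.

Now fix $m$ so large that $\varepsilon_mC_2\leq1/2$. The map $f^{n-m}$ sends the support of $\nu^{(i)}_n$ into $\{|P_m^{(i)}|=1\}$, where Lemma \ref{siu} applies. Integrate that inequality, and use (\ref{transfer}) for the term in $h$ and the first assertion for the term in $S$. For large $n$ we get
$$b_n\leq\tfrac12(1+b_{n-m})+O(1).$$
Hence $(b_n)$ is bounded, and (\ref{transfer}) gives the second assertion.
\end{proof}

\begin{corollary}\label{limit}
A subsequence of $(\mu_n)$ converges weakly to an invariant probability measure $\mu$ on $\C^k$. The function $h$ is $\mu$-integrable, and so is $\log|Q|$ for every nonzero polynomial $Q$.
\end{corollary}
\begin{proof}
The integrals $\int h\,d\mu_n$ are bounded. So $(\mu_n)$ is tight, and any limit $\mu$ integrates $h$. It is invariant because $f$ is continuous on $\C^k$. For $C$ large, the function $C(1+h)-\log|Q|$ is nonnegative and lower semicontinuous. Its integrals against $(f^j)_*\nu_n$, $N\leq j\leq n$, are bounded. Removing the first $N$ terms from $\mu_n$ does not change the limit, so this function is $\mu$-integrable.
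\end{proof}

\subsection{Entropy and Lyapunov exponents}

The entropy criterion of \cite{DTV} asks for the convergence of a logarithmic integral, whereas Proposition \ref{moments} only provides a bound. We therefore argue directly. The following lemma takes the place of Yomdin's theorem \cite{Yo}.

\begin{lemma}\label{area}
Let $g_0,\dots,g_{q-1}:\C\to\C^k$ be polynomial maps, with $g_0$ of degree one. Let $w\geq0$ be continuous and subharmonic on $\C$. Let $L_1,\dots,L_q\geq0$ be such that
\begin{itemize}
\item $\log(1+\|g_j\|^2)\leq L_j$ on $\{\|g_{j-1}\|\leq1\}$, for $1\leq j<q$;
\item $w\leq L_q$ on $\{\|g_{q-1}\|\leq1\}$.
\end{itemize}
Then the mass of $dd^cw$ on $\{\max_j\|g_j\|\leq1/2\}$ is at most $\prod_{j=1}^qC(1+L_j)$, where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
The function $\psi(z)=-3\log(1-\|z\|^2)$ is plurisubharmonic on the unit ball. Extended by zero, $e^{-\psi}$ is of class $\mathcal{C}^2$ on $\C^k$, and
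$$e^{-\psi}dd^c\psi\leq C\,dd^c\log(1+\|z\|^2).$$
Put $\psi_j=\sum_{i\leq j}\psi\circ g_i$, $\eta_j=e^{-\psi_j}$ and $\omega_j=\eta_j\,dd^c\psi_j$, the last two being extended by zero. Then $\eta_j$ is $\mathcal{C}^2$ with compact support, $\omega_j\geq0$, and
$$dd^c\eta_j=\eta_j\,d\psi_j\wedge d^c\psi_j-\omega_j\geq-\omega_j .$$
If $\phi$ is continuous and subharmonic with $0\leq\phi\leq L$ on the support of $\eta_j$, it follows that
\begin{equation}\label{parts}
\int\eta_j\,dd^c\phi=\int(L-\phi)(-dd^c\eta_j)\leq L\int\omega_j .
\end{equation}
We have $\int\omega_0\leq2C$ and $\omega_j\leq\omega_{j-1}+C\eta_{j-1}\,dd^c\log(1+\|g_j\|^2)$. By (\ref{parts}),
$$\int\omega_j\leq(1+CL_j)\int\omega_{j-1}.$$
Apply (\ref{parts}) once more with $j=q-1$ and $\phi=w$. Since $\eta_{q-1}\geq(3/4)^{3q}$ on the set considered, the lemma follows.
\end{proof}

We now come to the main result.

\begin{theorem}\label{main}
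Let $f$ be a dominant polynomial map of $\C^k$ with $\lambda_1>\lambda_2$. Then $f$ has an ergodic invariant probability measure on $\C^k$ of entropy
$$\log\lambda_1=h_{\rm top}(f).$$
This measure integrates $\log^+\|x\|$ and $\log|\det Df|$. It is hyperbolic, and its Lyapunov exponents satisfy (\ref{exponents}).
\end{theorem}
\begin{proof}
Let $\mu$ be the measure of Corollary \ref{limit}. We first show that its entropy is at least $\log\lambda$. Fix an integer $m\geq2$. Below, constants denoted by $C$ depend neither on $m$ nor on $n$, and $C_m$ may depend on $m$. Put
$$R=e^{m^2},\qquad\Lambda=2+\max_{\|x\|\leq R+1}\|Df(x)\|,\qquad\delta=\tfrac12\Lambda^{-m}.$$
Then $\log\Lambda\leq Cm^2$. If $x,f(x),\dots,f^m(x)$ all have norm at most $R$, the mean value inequality gives
\begin{equation}\label{lipschitz}
\|z-x\|\leq2\delta\ \Longrightarrow\ \|f^m(z)-f^m(x)\|\leq1 .
\end{equation}
Choose a finite partition $\xi$ of $\C^k$, with boundaries of $\mu$-measure zero, whose elements meeting $\{\|x\|\leq R\}$ have diameter at most $\delta$. Write $\xi^n=\bigvee_{j<n}f^{-j}\xi$.

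Let $n\geq m$ and $q=\lfloor n/m\rfloor$. For $0\leq j<q$, define the integer-valued function
$$\tau_j=\Big\lceil\max_{0\leq i\leq m}h\circ f^{jm+i}\Big\rceil .$$
By Proposition \ref{moments}, $\int\tau_j\,d\nu_n\leq Cm$. An $\mathbb{N}$-valued random variable of mean $s$ has entropy at most $1+\log(1+s)$. Together with the inequalities of Markov and Jensen, this gives
\begin{equation}\label{tau}
H_{\nu_n}(\tau_j)\leq C\log m,\quad\nu_n(\tau_j>m^2)\leq\frac Cm,\quad\int\log(1+\tau_j)\,d\nu_n\leq C\log m .
\end{equation}

Let $\mathcal{P}$ be the partition of the line $y=0$ generated by $\xi^n$ and by $\tau_0,\dots,\tau_{q-1}$. Take an atom $Y$ and a point $x\in Y$, and put $x_j=f^{jm}(x)$. Using the values of the $\tau_j$ on $Y$, define centers and radii by
$$(z_j,r_j)=(x_j,2\delta)\ \text{ if }\tau_j\leq m^2,\qquad(z_j,r_j)=(0,2e^{\tau_j})\ \text{ otherwise}.$$
The maps $g_j(t)=(f^{jm}(t,0)-z_j)/r_j$ have norm at most $1/2$ on $Y$. We apply Lemma \ref{area} to them, with $w=\log^+|P_n(t,0)|$. For $1\leq j<q$ there are two cases.
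\begin{itemize}
\item If $\tau_{j-1}\leq m^2$, then (\ref{lipschitz}) gives $\|g_j\|\leq\Lambda^m+1$ on $\{\|g_{j-1}\|\leq1\}$. We take $L_j=Cm^3$.
\item If $\tau_{j-1}>m^2$, then (\ref{rough}) and the bounds $\|z_j\|\leq R$, $r_j\geq2\delta$ allow us to take $L_j=Cm^3\lambda^m\tau_{j-1}$.
\end{itemize}
Since $n-(q-1)m<2m$, we can take $L_q=C_m(1+\tau_{q-1})$. The lemma gives
$$\nu_n(Y)\leq\frac1{d_n}\prod_{j=1}^qC(1+L_j).$$
Regard the $L_j$ as functions which are constant on each atom. By (\ref{tau}), for $j<q$,
$$\int\log(1+L_j)\,d\nu_n\leq C\log m+m\log\lambda\cdot\nu_n(\tau_{j-1}>m^2)\leq C\log m,$$
and the same integral for $j=q$ is at most $C_m$. Hence $H_{\nu_n}(\mathcal{P})\geq\log d_n-Cq\log m-C_m$. Subtracting the entropies of the $\tau_j$, we get
$$\frac1nH_{\nu_n}(\xi^n)\geq\log\lambda-C\frac{\log m}m-\frac{C_m}n .$$
By Misiurewicz's argument (see the proof of \cite[Lemma 4.5.2]{KH}), the entropy of $\mu$ relative to $\xi$ is at least the upper limit of the left-hand side along the subsequence defining $\mu$. That argument uses only the continuity of $f$, the weak convergence of the probability measures $\mu_n$, and the fact that $\xi$ is finite with $\mu$-null boundaries. Letting $m\to\infty$, we find that $\mu$ has entropy at least $\log\lambda$.

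By Corollary \ref{limit}, $\mu$ charges no algebraic hypersurface. So almost every ergodic component of $\mu$ gives no mass to the orbit of the indeterminacy set, and integrates $h$ and $\log|J|$, where $J=\det Df$. By Theorem \ref{upper}, these components have entropy at most $h_{\rm top}(f)\leq\log\lambda$. The entropy of $\mu$ is the mean of their entropies. Therefore almost all of them have entropy $\log\lambda=h_{\rm top}(f)$. Choose one.

The critical and indeterminacy sets of $f$ in $\PP^k$ lie in the union of $\{J=0\}$ and the hyperplane at infinity. The distance from $x\in\C^k$ to this union is $\gtrsim|J(x)|(1+\|x\|)^{-1-\deg J}$. So its logarithm is integrable, and Theorem \ref{dethelin} applies.
\end{proof}

\subsection{Examples}\label{examples}

\noindent\emph{Example 1.} For a polynomial automorphism of $\C^3$ we have $\lambda_2(f)=\lambda_1(f^{-1})$. So if $\lambda_1(f)\neq\lambda_1(f^{-1})$, our results apply to $f$ or to $f^{-1}$, and we obtain the following statement.\\

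\noindent\emph{Every polynomial automorphism of $\C^3$ with $\lambda_1(f)\neq\lambda_1(f^{-1})$ has an ergodic hyperbolic measure of maximal entropy $\log\max(\lambda_1(f),\lambda_1(f^{-1}))$.}\\

For instance, take $f(x_1,x_2,x_3)=(x_2,x_3,x_1+x_2^sx_3^r)$ with $r>s\geq1$. The degrees of the successive coordinates show that $\lambda_1$ and $\lambda_2$ are the positive roots of $T^2-rT-s$ and $T^2-sT-r$. Hence $\lambda_2\leq r<\lambda_1<r+1$. No power of $\lambda_1$ is an integer, so no iterate of $f$ is algebraically stable on $\PP^3$.\\

\noindent\emph{Example 2.} The bound $\lambda_2$ on the escape rate in $K$ is attained. For $r\geq s\geq2$, let
$$f(z,w)=\big(z(w^s+z)^r,\ w^s+z\big).$$
The topological degree is $\lambda_2=s$. From the first iterate on, the pair of degrees of the components evolves by $(\alpha,\beta)\mapsto((r+1)\alpha,\alpha)$. So $\lambda_1=r+1>\lambda_2$. On the invariant line $z=0$, the map is $w\mapsto w^s$, and the points with $|w|>1$ escape at the rate $\lambda_2$.\\

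\noindent\emph{Example 3.} The inequality $\lambda_1>\lambda_2$ has to be strict. The map $(z,w)\mapsto(z+1,w^2)$ has $\lambda_1=\lambda_2=2$ and no invariant probability measure on $\C^2$ (see \cite{Gu1}). The map $(z,w)\mapsto(e^{i\theta}z,(z-1)w^2)$, with $\theta/\pi$ irrational, has the same dynamical degrees. Its Green function vanishes on the lines $z=e^{-in\theta}$, $n\geq0$. For almost every $z$ on the unit circle, it is equal to
$$\max\Big(0,\ \log|w|+\sum_{j\geq0}2^{-j-1}\log|e^{ij\theta}z-1|\Big),$$
with a convergent series. This is positive for large $w$, so the Green function is not continuous. When $\lambda_2>\lambda_1$, the examples of \cite{Vi} show that escape rates can accumulate at $\lambda_1$.

\begin{thebibliography}{99}
\bibitem{Ab} M. Abboud, On the dynamics of endomorphisms of affine surfaces, preprint (2023).
\bibitem{AX} M. Abboud, J. Xie, Dynamical degrees of twisted rational maps, arXiv:2608.09275.
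\bibitem{BS} E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\C^2$. III, \emph{Math. Ann.} 294 (1992).
\bibitem{DF} N.-B. Dang, C. Favre, Spectral interpretations of dynamical degrees and applications, \emph{Ann. of Math.} 194 (2021).
\bibitem{DT} H. De Th\'elin, Sur les exposants de Lyapounov des applications m\'eromorphes, \emph{Invent. Math.} 172 (2008).
\bibitem{DTV} H. De Th\'elin, G. Vigny, Entropy of meromorphic maps and dynamics of birational maps, \emph{M\'em. Soc. Math. Fr.} 122 (2010).
\bibitem{DDG} J. Diller, R. Dujardin, V. Guedj, Dynamics of meromorphic maps with small topological degree III: geometric currents and ergodic theory, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).
\bibitem{DDS} T.-C. Dinh, R. Dujardin, N. Sibony, On the dynamics near infinity of some polynomial mappings in $\C^2$, \emph{Math. Ann.} 333 (2005).
\bibitem{DS1} T.-C. Dinh, N. Sibony, Dynamique des applications polynomiales semi-r\'eguli\`eres, \emph{Ark. Mat.} 42 (2004).
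\bibitem{DS2} T.-C. Dinh, N. Sibony, Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle, \emph{Ann. of Math.} 161 (2005).
\bibitem{FJ} C. Favre, M. Jonsson, Dynamical compactifications of $\C^2$, \emph{Ann. of Math.} 173 (2011).
\bibitem{GV} T. Gauthier, G. Vigny, Complex dynamics of birational maps of $\PP^k$ defined over a number field, arXiv:2303.12585.
\bibitem{Gu1} V. Guedj, Entropie topologique des applications m\'eromorphes, \emph{Ergodic Theory Dynam. Systems} 25 (2005).
\bibitem{Gu2} V. Guedj, Propri\'et\'es ergodiques des applications rationnelles, arXiv:math/0611302.
\bibitem{GS} V. Guedj, N. Sibony, Dynamics of polynomial automorphisms of $\C^k$, \emph{Ark. Mat.} 40 (2002).
\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.
\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
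\bibitem{MW} Y. Matsuzawa, L. Wang, Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps, arXiv:2212.05804.
\bibitem{Si} N. Sibony, Dynamique des applications rationnelles de $\PP^k$, \emph{Panor. Synth\`eses} 8 (1999).
\bibitem{Vi} G. Vigny, Dynamics semi-conjugated to a subshift for some polynomial mappings in $\C^2$, \emph{Publ. Mat.} 51 (2007).
\bibitem{Xi} J. Xie, Algebraic dynamics and recursive inequalities, arXiv:2402.12678.
\bibitem{Yo} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).
\end{thebibliography}

\end{document}
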